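\documentclass[12pt, a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{{\rm (\theenumi)}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\cM}{\mathcal{M}_0}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\crad}{\operatorname{crad}}

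\title{SLE on parallel slit half-planes with many slits: \\ massive limits and Fermat's principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the limits of Lawler's SLE$_\kappa$ on multiply connected domains, $0<\kappa<8/3$, when the holes stay in a compact set and are otherwise arbitrary in number, size and shape. The SLE measure is continuous in total variation under convergence of the Dirichlet problem in the sense of Dal Maso and Mosco. Its limits are massive SLEs indexed by capacitary measures, and each of these is a limit of SLEs on parallel slit half-planes. The continuity fails at $\kappa=8/3$. We then prove that massive SLE obeys Fermat's principle. For the mass $mq(z)$ with $m\to\infty$, the free energy is asymptotic to a constant times $m$ times the distance between the endpoints in the metric $q(z)|dz|$, and the curve concentrates on the geodesics of this metric.
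\end{abstract}

\section{Introduction}
\label{sec:intro}

A \emph{parallel slit half-plane} is the upper half-plane $\HH$ with finitely many disjoint horizontal segments removed. These domains are the standard setting for the Komatu--Loewner equation, whose general theory was developed by Murayama~\cite{Mu}. A main motivation for that theory is to understand the Schramm--Loewner evolution (SLE) on multiply connected domains; see Bauer and Friedrich~\cite{BF}, Chen and Fukushima~\cite{CF}, and \cite[Section~9.2]{Mu}. In these works the number $N$ of slits is fixed, and the slits move in a space of dimension $3N$.

In this paper we ask how SLE depends on the domain when $N$ is unbounded, and which random curves arise as $N\to\infty$. We study the extension of SLE due to Lawler~\cite{La09,La11}, which is conformally invariant, reversible and has the domain Markov property. Let $A\subset\HH$ be a union of slits. Lawler's measure in $\HH\setminus A$ has the density
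\begin{equation}\label{eq:lawler}
\mathbf 1_{\{\gamma\cap A=\emptyset\}}\exp\Bigl(\frac{\mathbf c}{2}\,\fm\{\ell\subset\HH:\ \ell\text{ meets }\gamma\text{ and }A\}\Bigr)
\end{equation}
with respect to chordal SLE$_\kappa$ in $\HH$. Here $\fm$ is the Brownian loop measure and $\mathbf c=(3\kappa-8)(6-\kappa)/(2\kappa)$ is the central charge. We treat the whole range $\mathbf c<0$ of simple curves, that is, $0<\kappa<8/3$.

For the Laplace operator the corresponding question has a classical answer. Many small holes can act in the limit as a potential (Marchenko and Khruslov~\cite{MK}, Cioranescu and Murat~\cite{CM}). Dal Maso and Mosco~\cite{DM} showed that the limits of Dirichlet problems in arbitrary domains are exactly the operators $-\Delta+\mu$, where $\mu$ is a measure, possibly infinite, that does not charge polar sets. Our first result is that SLE$_\kappa$ extends continuously to this compactification, with no hypothesis on the geometry of the holes. The limit is SLE$_\kappa$ weighted by the Brownian loops that $\mu$ kills, and we call it \emph{massive SLE$_\kappa$}. Thus conformally invariant curves on domains of large connectivity converge to off-critical curves.

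Our second result describes these curves when the mass is large. They lose their fractal character and follow the geodesics of the conformal metric given by the mass. The two results together show that slits can steer SLE along the path of a light ray in a medium with any given refractive index.

Let us review the related work. Massive SLE was proposed by Makarov and Smirnov~\cite{MS} for five values of $\kappa$, and for $\kappa=2$ also by Bauer, Bernard and Kyt\"ol\"a~\cite{BBK}. Questions~4.9 and 4.12 of \cite{MS} ask about other values of $\kappa$ and about large mass. The case $\kappa=2$ was developed by Chelkak and Wan~\cite{CW} and by Berestycki and Haunschmid-Sibitz~\cite{BH}, and the case $\kappa=4$ by Papon~\cite{Pa}. The massive loop measure is due to Camia~\cite{Ca}. For $\kappa=2$ our weight is the continuum form of the density of the massive loop-erased walk with respect to the ordinary one, and our definition is modeled on this case. There, the link between SLE$_2$, loops and Brownian motion (see Berestycki and Sauzedde~\cite{BS}) offers a route to questions of our kind through linear equations. For other $\kappa$ no such route is known. We know of no earlier theorem on SLE with an unbounded number of holes, or on the large-mass limit for general $\kappa$.

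We add some remarks on the methods. The convergence of the Dirichlet problem controls macroscopic loops only, whereas \eqref{eq:lawler} involves loops of all sizes. We show that small loops can contribute only if the limiting weight vanishes anyway. The proof combines a stopping-time argument of Calder\'on--Zygmund type, the quasi-additivity of logarithmic capacity, and the fact that SLE has dimension less than two. For Fermat's principle we adapt the concatenation of bridges from the theory of self-avoiding walk (Hammersley and Welsh~\cite{HW}; see Ioffe~\cite{Io} for straight limits in the subcritical phase). SLE curves cannot literally be cut and concatenated. We replace these operations by inequalities between partition functions, arranged so that every auxiliary domain is simply connected. The Komatu--Loewner equation itself is not used, since our estimates must be uniform in $N$.

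Section~\ref{sec:results} states the results. Section~\ref{sec:loops} gives estimates on killed loops, and Section~\ref{sec:proof1} proves the continuity theorem. Section~\ref{sec:surgery} develops the cutting and gluing inequalities, from which Section~\ref{sec:proof2} derives Fermat's principle. Section~\ref{sec:application} applies the results to slit domains, and Section~\ref{sec:conclusion} lists what remains open.

\section{Main results}
\label{sec:results}

\subsection{Setting}
\label{sec:setting}

Throughout, $0<\kappa<8/3$ and
\[
h:=\frac{6-\kappa}{2\kappa}>0,\qquad a:=-\frac{\mathbf c}{2}>0,\qquad \beta:=1-\frac\kappa8>0 .
\]
Let $D\subsetneq\C$ be a simply connected domain with distinct prime ends $x,y$. We write $\PP=\PP_D^{x,y}$ for the law of chordal SLE$_\kappa$. The curve $\gamma$ is simple, lies in $D$ apart from its ends, and is reversible~\cite{RS,Zh}. We use the one-point estimate~\cite{Be,LR}
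\begin{equation}\label{eq:onepoint}
\PP\bigl(\crad_{D\setminus\gamma}(z)\le s\,\crad_D(z)\bigr)\le Cs^{\beta},\qquad z\in D,\ 0<s\le1,
\end{equation}
where $\crad$ is the conformal radius and $C$ depends only on $\kappa$.

Brownian motion has generator $\Delta$. The loop measure~\cite{LW} is $\fm=\int_0^\infty\fm_T\,dT/T$, where $\fm_T$ is the integral over $z\in\C$ of the unnormalized bridge measure from $z$ to $z$ of duration $T$.

Let $\cM$ be the set of Borel measures on $\C$ with values in $[0,\infty]$ that vanish on polar sets. Two of them are identified if they give the same value to $\int u^2d\mu$ for all quasi-continuous $u\in H^1(\C)$. For a compact set $A$, the measure $\infty_A\in\cM$ is infinite on sets whose intersection with $A$ is non-polar, and zero on all others. Let $\cM(S)$ consist of the measures vanishing off a compact set $S$. We write $\mu_n\to\mu$ if, for every bounded open $\Omega$, the solution operators of $-\Delta u+\mu_nu=f$, $u\in H_0^1(\Omega)$, converge strongly in $L^2(\Omega)$ to that of $\mu$. (This is usually called $\gamma$-convergence.) We use three known facts.
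\begin{enumerate}
\renewcommand{\labelenumi}{{\rm (M.\arabic{enumi})}}
\item $\cM$ is compact and metrizable, and $\cM(S)$ is closed \cite[Section~4]{DM}.
\item Each $\mu\in\cM(S)$ is a limit of measures $\infty_{A_n}$, with compact sets $A_n$ contained in any given neighborhood of $S$ \cite{DM,DMM}.
\item The semigroup $P_t^{\mu,\Omega}$ of the form $\int|\nabla u|^2+\int u^2d\mu$ on $H^1_0(\Omega)$ is that of Brownian motion killed by a multiplicative functional associated with $\mu$, and on leaving $\Omega$ \cite{BDM}.
\end{enumerate}

Replacing the heat kernel by the kernel of $P_t^{\mu,\Omega}$ in the finite-dimensional distributions of $\fm_T$ gives, consistently in $\Omega$, a measure $\fs^\mu\le\fm$ of \emph{surviving} loops. The measure of \emph{killed} loops is $\fk^\mu:=\fm-\fs^\mu$. In the two basic examples,
\[
\frac{d\fk^\mu}{d\fm}(\ell)=\mathbf 1_{\{\ell\cap A\ne\emptyset\}}\quad(\mu=\infty_A),\qquad
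\frac{d\fk^\mu}{d\fm}(\ell)=1-e^{-\int_0^Tq(\ell_t)^2dt}\quad(\mu=q^2dz).
\]

\begin{definition}
For $\mu\in\cM$ put
\[
\Lambda_D^\mu(\gamma):=\fk^\mu\{\ell\subset D:\ \ell\cap\gamma\neq\emptyset\},\qquad
\nu^\mu:=e^{-a\Lambda^\mu_D(\gamma)}\,\PP .
\]
If the total mass $|\nu^\mu|$ is positive, we call $\PP^\mu:=\nu^\mu/|\nu^\mu|$ \emph{massive SLE$_\kappa$} with potential $\mu$. We write $\nu^A$, $\PP^A$, $\fk^A$ when $\mu=\infty_A$.
\end{definition}

If $A\subset D$ is a finite union of non-degenerate continua, then $\Lambda_D^{A}(\gamma)=\infty$ whenever $\gamma$ meets $A$. Hence $\nu^A$ is Lawler's measure \eqref{eq:lawler}. If $S\subset D$ is compact, then $\gamma$ avoids $S$ with positive probability. Therefore $|\nu^\mu|\ge|\nu^S|>0$ for all $\mu\in\cM(S)$.

\subsection{Continuity with respect to the domain}

\begin{theorem}\label{thm:cont}
Let $S\subset D$ be compact. If $\mu_n\to\mu$ in $\cM(S)$, then $\nu^{\mu_n}\to\nu^\mu$ and $\PP^{\mu_n}\to\PP^\mu$ in total variation.
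\end{theorem}

The theorem applies in particular to $\mu_n=\infty_{A_n}$ with arbitrary compact sets $A_n\subset S$. It leads to a description of all limits.

\begin{theorem}\label{thm:closure}
\begin{enumerate}
\item Let $S\subset D$ be compact. Every sequence of compact sets $A_n\subset S$ has a subsequence along which $\nu^{A_n}\to\nu^\mu$ in total variation for some $\mu\in\cM(S)$.
\item For every $\mu\in\cM$ there are finite unions $A_n\subset D$ of disjoint horizontal slits such that $\nu^{A_n}\to\nu^\mu$ in total variation. If $\mu\in\cM(S)$, the slits can be taken in any neighborhood of $S$.
\end{enumerate}
\end{theorem}

The limits have the properties expected of a massive SLE.

\begin{proposition}\label{prop:massive}
Let $\mu=q^2dz$ with $q\in L^2(D)$. Then $\PP^\mu$ is equivalent to $\PP$, and its driving function is $\sqrt\kappa B_t$ plus an absolutely continuous drift. It is reversible and has the domain Markov property. It is conformally covariant, with $q|dz|$ transforming as a metric.
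\end{proposition}

\subsection{Fermat's principle}

Let $D$ be a bounded Jordan domain with analytic boundary, and let $q$ be continuous and positive on $\overline D$. Let $d_q(z,w)$ be the infimum of $\int q|dz|$ over paths from $z$ to $w$ in $\overline D$. The set
\[
\Gamma_q:=\{z\in\overline D:\ d_q(x,z)+d_q(z,y)=d_q(x,y)\}
\]
is the union of the shortest paths from $x$ to $y$.

\begin{theorem}\label{thm:fermat}
There is a constant $\sigma\in(0,\infty)$, depending only on $\kappa$, such that the following hold for $\mu_m:=m^2q^2dz$.
\begin{enumerate}
\item $\displaystyle\lim_{m\to\infty}\frac1m\log|\nu^{\mu_m}|=-\sigma\,d_q(x,y)$.
\item For every $\delta>0$ there is $c>0$ such that, for all large $m$,
\[
\PP^{\mu_m}\Bigl(\sup_{z\in\gamma}\dist(z,\Gamma_q)\ge\delta\Bigr)\le e^{-cm}.
\]
\end{enumerate}
In particular, if the shortest path is unique, then $\gamma$ converges to it in probability in the Hausdorff metric.
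\end{theorem}

For example, if $q$ is constant and $D$ is convex, the limit is the straight segment from $x$ to $y$.

\section{Analysis of killed loops}
\label{sec:loops}

\subsection{Dependence on the potential}

\begin{lemma}\label{lem:weak}
If $\mu_n\to\mu$, then $\int F\,d\fk^{\mu_n}\to\int F\,d\fk^\mu$ for every $F\in L^1(\fm)$.
\end{lemma}

\begin{proof}
Fix a bounded open set $\Omega$. The solution operators are self-adjoint and map the unit ball of $L^2(\Omega)$ into a fixed bounded subset of $H^1_0(\Omega)$. By Rellich's theorem their strong convergence is convergence in norm. Hence $P_t^{\mu_n,\Omega}\to P_t^{\mu,\Omega}$ in norm for $t>0$. The traces of these operators are at most that of $P_t^{0,\Omega}$. Writing $P_t=P_{t/2}P_{t/2}$, we obtain convergence in trace norm.

For loops in $\Omega$ of duration $T$, the integral of a cylinder function against the surviving measure is a trace $\operatorname{Tr}(f_1P_{t_1}\cdots f_kP_{t_k})$. These integrals therefore converge. The densities with respect to $\fm_T$ lie in $[0,1]$, so the convergence extends to all $\fm_T$-integrable functions. It remains to integrate in $T$ and let $\Omega$ increase to $\C$.
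\end{proof}

\begin{lemma}\label{lem:mean}
If $\mu=q^2dz$, then $\EE[\Lambda_D^\mu(\gamma)]\le C\int_Dq^2dz$, where $C$ depends only on $\kappa$.
\end{lemma}

\begin{proof}
Use $1-e^{-s}\le s$ and move the root of the loop to the point at which $q^2$ is evaluated. If $p^V_T$ is the heat kernel of $V$, this gives
\[
\Lambda_D^\mu(\gamma)\le\int_Dq(z)^2\int_0^\infty(p_T^D-p_T^{D\setminus\gamma})(z,z)\,dT\,dz
=\frac1{2\pi}\int_Dq(z)^2\log\frac{\crad_D(z)}{\crad_{D\setminus\gamma}(z)}\,dz .
\]
The expectation of the logarithm is bounded by \eqref{eq:onepoint}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:massive}]
By Lemma~\ref{lem:mean} the density is almost surely positive. The statement on the driving function is then Girsanov's theorem. The weight depends only on the trace of $\gamma$, which gives reversibility. If $\eta$ is an initial segment of $\gamma$ and $\gamma'$ is the remainder, then
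\begin{equation}\label{eq:additive}
\Lambda^\mu_D(\gamma)=\Lambda^\mu_D(\eta)+\Lambda^\mu_{D\setminus\eta}(\gamma'),
\end{equation}
which gives the domain Markov property. Finally, $\fm$ is conformally invariant up to the Brownian time change, and this time change preserves $\int q(\ell_t)^2dt$ when $q|dz|$ transforms as a metric.
\end{proof}

\subsection{Loops and logarithmic capacity}

Let $A$ be compact. For a closed square $Q$ with center $z_Q$ and side $s$, put
\[
\theta_A(Q):=\Bigl(\log\frac{100s}{\capa(A\cap\bar B(z_Q,4s))}\Bigr)^{-1}\in[0,1),
\]
where $\capa$ is logarithmic capacity. Let $N_0:=217^2$, and fix an integer $L$ with $2N_0\le L^{\beta/2}$. The \emph{children} of $Q$ are the $L^2$ squares of side $s/L$ into which it divides. We call $Q$ \emph{light} if
\[
\theta_A(Q)\le\theta_0:=\frac1{2\log L}.
\]

\begin{lemma}\label{lem:quasi}
If $Q'$ is light, then the sum of $\theta_A(Q)$ over the children $Q$ of $Q'$ is at most $2N_0\,\theta_A(Q')$.
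\end{lemma}

\begin{proof}
Let $s$ be the side of the children and $\Sigma>0$ the sum. For $\theta_A(Q)>0$, let $\omega_Q$ be the equilibrium measure of $A\cap\bar B(z_Q,4s)$. By Frostman's theorem~\cite[Theorem~3.3.4]{Ra},
\[
\int\log\frac{100s}{|u-v|}\,\omega_Q(dv)\le\frac1{\theta_A(Q)}\qquad\text{for all }u\in\C .
\]
The integral is non-positive if $|u-z_Q|\ge104s$. So for each $u$ it is positive for at most $N_0$ children.

The probability measure $\omega:=\Sigma^{-1}\sum_Q\theta_A(Q)\omega_Q$ is carried by $A\cap\bar B(z_{Q'},4Ls)$. Consequently
\[
\frac1{\theta_A(Q')}\le\iint\log\frac{100Ls}{|u-v|}\,\omega(du)\,\omega(dv)\le\log L+\frac{N_0}{\Sigma}.
\]
Since $\log L\le1/(2\theta_A(Q'))$, the claim follows.
\end{proof}

\begin{lemma}\label{lem:compare}
There is $C$, depending only on $L$, such that the following hold for every compact $A$ and every square $Q$ of side $s$.
\begin{enumerate}
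\item $\fk^A\{\ell:\ \ell\cap Q\neq\emptyset,\ s/L<\diam\ell\le s\}\le C\theta_A(Q)$.
\item If a curve $\gamma$ meets $Q$ and leaves $B(z_Q,10s)$, then
\[
\fk^A\{\ell\subset\bar B(z_Q,40s):\ \ell\cap\gamma\ne\emptyset,\ \diam\ell>s\}\ge\theta_A(Q)/C .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E\subset\bar B(w,\rho)$ be compact. Root each loop at its farthest point from $w$. Then $\fm$ becomes a constant times the integral, over $r>0$ and $\zeta\in\partial B(w,r)$, of the Brownian bubble measure at $\zeta$ in $B(w,r)$; see \cite[Section~4]{LW}.

Let $r\ge2\rho$. A bubble that hits $E$ consists of an excursion from $\zeta$ to $E$, followed by a Brownian path weighted by the Poisson kernel at $\zeta$. This kernel is comparable to $1/r$ on $\bar B(w,r/2)$. The mass of the excursions, integrated over $\zeta$, is a constant times the Green capacity of $E$ in $B(w,r)$. On $E\times E$ the Green function differs from $\log(r/|u-v|)$ by at most $\log(4/3)$, and $\log(r/\capa E)\ge\log2$. Thus, with absolute constants,
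\begin{equation}\label{eq:bubble}
\fm\Bigl\{\ell\text{ meets }E,\ \max_t|\ell_t-w|\in dr\Bigr\}\asymp\frac{dr}{r\log(r/\capa E)},\qquad r\ge2\rho .
\end{equation}

For (i), the loops in question lie in $\bar B(z_Q,2s)$. Cover this disk by $O(L^2)$ closed disks of radius $\rho=s/(4L)$ centered in it. Apply \eqref{eq:bubble} to the intersection $E$ of $A$ with each of them, for $2\rho\le r\le2s$. We have $\log(r/\capa E)\ge\max\{\log2,\ \theta_A(Q)^{-1}-\log(200L)\}$, which is at least $c(L)/\theta_A(Q)$.

For (ii), take $w=z_Q$, $E=A\cap\bar B(w,4s)$ and $20s\le r\le40s$. After hitting $E$, the path makes a circuit around the annulus $\{5s<|z-w|<10s\}$ with conditional probability bounded below. In that case it meets $\gamma$.
\end{proof}

\section{Proof of Theorems~\ref{thm:cont} and \ref{thm:closure}}
\label{sec:proof1}

\begin{proposition}\label{prop:core}
Let $S\subset D$ be compact, let $A_n\subset S$ be compact, and let $\mu\in\cM$. Suppose that $\int F\,d\fk^{A_n}\to\int F\,d\fk^\mu$ for all $F\in L^1(\fm)$. Then $\nu^{A_n}\to\nu^\mu$ in total variation.
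\end{proposition}

\begin{proof}
Write $\Lambda_n=\Lambda_D^{A_n}(\gamma)$ and $\Lambda=\Lambda_D^\mu(\gamma)$. Let $\Lambda_n(r,R]$ and $\Lambda(r,R]$ be the contributions of loops with diameter in $(r,R]$. All these loops meet $S$. The loops in $D$ that meet $S$ and have diameter greater than $r>0$ have finite $\fm$-measure. Hence, for every $\gamma$,
\begin{equation}\label{eq:macro}
\Lambda_n(r,R]\to\Lambda(r,R],\qquad 0<r<R\le\infty .
\end{equation}
In particular $\Lambda_n\to\infty$ on $\{\Lambda=\infty\}$. By bounded convergence, it suffices to prove that $\Lambda_n\to\Lambda$ in probability on $\{\Lambda<\infty\}$. By \eqref{eq:macro}, this amounts to showing that small loops are negligible on this event.

Let $\mathcal Q_k$ be the grid of closed squares of side $s_k=L^{-k}$, and put $\theta_n=\theta_{A_n}$. Only squares within distance $4s_k$ of $S$ can have $\theta_n>0$. Let $k_0$ be so large that, for $k\ge k_0$, such a square satisfies $\bar B(z_Q,40s_k)\subset D$. By \eqref{eq:onepoint} and Koebe's theorem it also satisfies $\PP(\gamma\cap Q\ne\emptyset)\le Cs_k^\beta$. Put
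\[
X_n(k):=\sum_{Q\in\mathcal Q_k,\ Q\cap\gamma\neq\emptyset}\theta_n(Q).
\]
A given loop belongs to the family in Lemma~\ref{lem:compare}~(ii) for a bounded number of squares of all generations. So Lemma~\ref{lem:compare} gives a constant $C_1$, depending only on $L$, such that for $k_1\ge k_0$,
\begin{equation}\label{eq:twosided}
\Lambda_n(0,s_{k_0}]\le C_1\sum_{k\ge k_0}X_n(k),\qquad
\sum_{k=k_0}^{k_1}X_n(k)\le C_1\Lambda_n(s_{k_1},80s_{k_0}] .
\end{equation}

For $k>k_0$, call $Q\in\mathcal Q_k$ \emph{good} if its ancestors of generations $k_0,\dots,k-1$ are all light for $A_n$. Iterating Lemma~\ref{lem:quasi}, we get
\[
\sum_{Q\in\mathcal Q_k\text{ good}}\theta_n(Q)\le(2N_0)^{k-k_0}\sum_{Q\in\mathcal Q_{k_0}}\theta_n(Q)\le C(k_0)L^{\beta k/2}.
\]
Let $Y_n$ be the sum of $\theta_n(Q)$ over all good squares of generations $k>k_1$ that meet $\gamma$. Then, uniformly in $n$,
\begin{equation}\label{eq:Y}
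\EE[Y_n]\le C(k_0)\sum_{k>k_1}L^{-\beta k/2}.
\end{equation}

Let $0<\varepsilon<\theta_0$. Suppose that $\sum_{k=k_0}^{k_1}X_n(k)\le\varepsilon$ and $Y_n\le\varepsilon$. Then every square of generations $k_0,\dots,k_1$ that meets $\gamma$ is light. We claim that every later square $Q$ meeting $\gamma$ is good and light. Indeed, its ancestors meet $\gamma$ and are light by induction. So $Q$ is good, and $\theta_n(Q)\le Y_n\le\theta_0$. It follows that $\sum_{k\ge k_0}X_n(k)\le2\varepsilon$.

Combining this with \eqref{eq:macro} and \eqref{eq:twosided}, we obtain
\begin{multline*}
\limsup_n\PP\bigl(\Lambda<\infty,\ \Lambda_n(0,s_{k_0}]>2C_1\varepsilon\bigr)\\
\le\PP\bigl(\Lambda<\infty,\ C_1\Lambda(0,80s_{k_0}]\ge\varepsilon\bigr)+\varepsilon^{-1}\sup_n\EE[Y_n].
\end{multline*}
The last term tends to zero as $k_1\to\infty$ by \eqref{eq:Y}. The other term on the right tends to zero as $k_0\to\infty$. This proves the required convergence in probability.
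\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
Fix a compact neighborhood $S'\subset D$ of $S$ and a metric on $\cM$. By (M.2), Lemma~\ref{lem:weak} and Proposition~\ref{prop:core}, there are compact sets $A_n\subset S'$ such that $\infty_{A_n}$ is within $1/n$ of $\mu_n$ and $\nu^{A_n}$ is within $1/n$ of $\nu^{\mu_n}$. Then $\infty_{A_n}\to\mu$. The same lemma and proposition give $\nu^{A_n}\to\nu^\mu$. Since $|\nu^\mu|>0$, the normalized measures converge as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closure}]
Part (i) follows from (M.1) and Theorem~\ref{thm:cont}. For (ii) we make four successive approximations, each in total variation.

First, let $\mu_k$ be the restriction of $\mu$ to the $k$-th set of a compact exhaustion of $D$. Then $\Lambda_D^{\mu_k}\uparrow\Lambda^\mu_D$, so we may assume $\mu\in\cM(S)$. Second, by (M.2) and Theorem~\ref{thm:cont} we may assume $\mu=\infty_A$ with $A$ compact. Third, $A$ is a decreasing intersection of finite unions $A_k$ of closed dyadic squares. A loop meets $A$ if and only if it meets every $A_k$. So Proposition~\ref{prop:core} applies, and we may assume that $A$ is such a union.

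Finally, put $A_j:=A\cap\{\operatorname{Im}z\in2^{-j}\mathbb Z\}$, which is a finite union of disjoint horizontal slits. Almost every loop that meets $A$ enters its interior, and therefore meets $A_j$ for all large $j$. Hence $\Lambda^{A_j}_D\uparrow\Lambda_D^A$.
\end{proof}

\section{Cutting and gluing}
\label{sec:surgery}

In this section $\mu=q^2dz$ with $q$ bounded on $\C$, and we drop the superscript $\mu$. Domains are simply connected and have locally connected boundary. Boundary points are understood as prime ends. Two domains \emph{agree near $x$} if they share a neighborhood of the prime end $x$.

\subsection{Poisson kernels}

Let $K_V(z,x)$ and $H_V(x,y)$ be the Poisson kernel and the boundary Poisson kernel of $V$, normalized by $K_\HH(z,x)=\operatorname{Im}z/|z-x|^2$ and $H_\HH(x,y)=|x-y|^{-2}$. They depend on a choice of chart at each boundary point. We use arc length at analytic points and the square root at the tip of a straight slit. At the tip of a curve we use any chart, the same for all domains that agree there. Both kernels increase with the domain.

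For $(V,x,y)=(\HH,0,\infty)$ we have $K(z,x)K(z,y)/H(x,y)=\sin^2\arg z$. By conformal invariance,
\begin{equation}\label{eq:HK}
H_V(x,y)\ge K_V(z,x)K_V(z,y),
\end{equation}
with equality if $z$ lies on the hyperbolic geodesic from $x$ to $y$.

\begin{lemma}\label{lem:ball}
Let $\Omega$ be a domain in the Riemann sphere containing $B=B(w,r)$. Let $\zeta\in\partial B\cap\partial\Omega$ be the prime end reached along a radius. Suppose that the complement of $\Omega$ is not contained in $B(\zeta,r)$. There is an absolute constant $C$ such that:
\begin{enumerate}
\item $K_\Omega(z,\zeta)\le CK_\Omega(w,\zeta)$ whenever $|z-\zeta|\ge r/2$;
\item $K_\Omega(w,\zeta)\le CK_{\Omega'}(w,\zeta)$ whenever $\Omega'\subset\Omega$ contains $B$ and the component $U$ of $\Omega\cap B(\zeta,r)$ that meets $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $p\in B$ with $|p-\zeta|<r/8$, and let $u$ be the Green function of $\Omega$ with pole $p$, extended by zero. It is subharmonic off $p$ and superharmonic in $B$. Let $z^*$ be the reflection of $z$ in $\partial B$. The function $u(z^*)-u(z)$ is superharmonic in $\Omega\setminus\bar B$ and non-negative on its boundary. So $u(z)\le u(z^*)$ outside $B$.

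If $|z-\zeta|=r/2$, the mean value inequality on $B(z,r/4)$ now gives
\[
u(z)\le Cr^{-2}\int_Bu\le C\pi\,u(w).
\]
By the maximum principle this bound holds for $|z-\zeta|\ge r/2$. Let $p\to\zeta$ along the radius.

(ii) Let $B(w',\varepsilon r)\subset B$ be tangent to $\partial B$ at $\zeta$. Stop Brownian motion from $w'$ on leaving $U$. By Beurling's estimate, it stops at a point of $\Omega$ with probability at most $C\sqrt\varepsilon$. Part (i) for the small disk gives
\[
K_\Omega(w',\zeta)\le K_U(w',\zeta)+C\sqrt\varepsilon\,K_\Omega(w',\zeta).
\]
Choose $\varepsilon$ so that $C\sqrt\varepsilon\le1/2$, and apply Harnack's inequality in $B$.
\end{proof}

\subsection{Change of domain}

Define
\[
Q_V^{x,y}:=H_V(x,y)^h\,e^{-a\Lambda_V(\gamma)}\,\PP_V^{x,y},\qquad Z_V(x,y):=|Q_V^{x,y}|\le H_V(x,y)^h .
\]
We write $\fm[\eta;V,V']$ for the $\fm$-measure of the loops that meet $\eta$ and lie in $V$ but not in $V'$. The symbols $\fs[\eta;V,V']$ and $\fk[\eta;V,V']$ are defined in the same way.

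Let $V'\subset V$ agree near $x$ and $y$. For $q=0$, the restriction formula \cite{LSW,LW,La09} says that $Q_{V'}^{x,y}$ has density $\mathbf 1_{\{\gamma\subset V'\}}e^{-a\fm[\gamma;V,V']}$ with respect to $Q_V^{x,y}$. We have $\Lambda_V=\Lambda_{V'}+\fk[\gamma;V,V']$. Hence, for general $q$,
\begin{equation}\label{eq:mono}
Q^{x,y}_{V'}=\mathbf 1_{\{\gamma\subset V'\}}\,e^{-a\fs[\gamma;V,V']}\,Q_V^{x,y}\le Q_V^{x,y}.
\end{equation}

In what follows $\eta$ is the initial segment of a curve up to the first hitting time of a closed set, and $t$ is its tip. The next formula is well known for $q=0$; see \cite{Du,La11}.

\begin{lemma}\label{lem:change}
\begin{enumerate}
\item Let $V$ and $V'$ agree near $x$, and let $y\in\partial V$, $v\in\partial V'$. On segments $\eta$ from $x$ that lie in $V\cap V'$,
\[
\frac{Q_V^{x,y}(d\eta)}{Z_{V\setminus\eta}(t,y)}
=e^{a\fs[\eta;V,V']-a\fs[\eta;V',V]}\,\frac{Q_{V'}^{x,v}(d\eta)}{Z_{V'\setminus\eta}(t,v)} .
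\]
\item Let $V_1$ and $V_2$ agree with $V$ near $x$ and $y$, respectively. Let $\eta_1$ be an initial segment of the curve and $\eta_2$ an initial segment of its reversal, with tips $t_1,t_2$. On disjoint pairs with $\eta_i$ in $V\cap V_i$,
\[
Q_V^{x,y}(d\eta_1,d\eta_2)=\frac{e^{a\Theta}\,Z_{V\setminus(\eta_1\cup\eta_2)}(t_1,t_2)}{Z_{V_1\setminus\eta_1}(t_1,v_1)\,Z_{V_2\setminus\eta_2}(t_2,v_2)}\,Q_{V_1}^{x,v_1}(d\eta_1)\,Q_{V_2}^{y,v_2}(d\eta_2),
\]
where
\[
\Theta=\fs[\eta_1;V,V_1]-\fs[\eta_1;V_1,V]+\fs[\eta_2;V\setminus\eta_1,V_2]-\fs[\eta_2;V_2,V\setminus\eta_1].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:additive} and the Markov property, the left side of (i) equals
\[
e^{-a\Lambda_V(\eta)}\Bigl(\frac{H_V(x,y)}{H_{V\setminus\eta}(t,y)}\Bigr)^h\,\PP_V^{x,y}(d\eta).
\]
This measure does not depend on $y$, by the change-of-target formula for SLE~\cite{SW}. So we may replace $y$ and $v$ by one point of the common boundary near $x$.

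Let $V''$ be the component of $V\cap V'$ at $x$. Apply \eqref{eq:mono} to $V''\subset V$ and to $V''\subset V'$, and integrate out the remainder of the curve. This expresses the measure for $V''$ in terms of each of the two measures in (i), and (i) follows.

For (ii), apply (i) to $\eta_1$. Given $\eta_1$, the reversed remainder has the law of $Q_{V\setminus\eta_1}^{y,t_1}$, normalized. Apply (i) to this measure and $\eta_2$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $\Omega\subset\C$ contain $B(w_1,r)$ and $B(w_2,r)$, where $|w_1-w_2|\le3r/2$. Let $\zeta_i\in\partial B(w_i,r)\cap\partial\Omega$ be distinct, and let $q\le\lambda$ on $B(w_1,4r)$. Then, with constants depending only on $\kappa$,
\[
Q_\Omega^{\zeta_1,\zeta_2}\bigl(\gamma\subset B(w_1,4r)\bigr)\ge c\,e^{-C\lambda^2r^2}\bigl(K_\Omega(w_1,\zeta_1)K_\Omega(w_2,\zeta_2)\bigr)^h .
\]
\end{lemma}

\begin{proof}
Let $\Omega'$ be the component of $\Omega\cap B(w_1,4r)$ containing $w_1$. By \eqref{eq:mono}, the left side is at least $Z_{\Omega'}(\zeta_1,\zeta_2)$. By Jensen's inequality and Lemma~\ref{lem:mean}, this is at least $e^{-C\lambda^2r^2}H_{\Omega'}(\zeta_1,\zeta_2)^h$. Now use \eqref{eq:HK} at $z=w_1$, Harnack's inequality in the union of the two disks, and Lemma~\ref{lem:ball}~(ii).
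\end{proof}

\subsection{The two inequalities}

\begin{lemma}[Gluing]\label{lem:glue}
Let $V_1,V_2$ be disjoint domains whose intersections with $B(v,s)$ are the two halves of this disk cut by a diameter $J$. Put $V=V_1\cup J\cup V_2$. Let $x\in\partial V_1\setminus\overline{V_2}$ and $y\in\partial V_2\setminus\overline{V_1}$ lie outside $\bar B(v,s)$. If $q\le1/s$ on $B(v,2s)$, then
\[
Z_V(x,y)\ge c_0\,s^{2h}\,Z_{V_1}(x,v)\,Z_{V_2}(v,y),
\]
where $c_0>0$ depends only on $\kappa$.
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:change}~(ii) with $v_1=v_2=v$, stopping both segments on hitting $\bar B(v,s/2)$. The negative terms of $\Theta$ vanish, since $V_1\subset V$ and $V_2\subset V\setminus\eta_1$. Put $\Omega=V\setminus(\eta_1\cup\eta_2)$. Lemma~\ref{lem:local} with $w_1=w_2=v$ gives
\[
Z_\Omega(t_1,t_2)\ge c\bigl(K_\Omega(v,t_1)K_\Omega(v,t_2)\bigr)^h.
\]

Let $p_i\in V_i$ be the point at distance $s/4$ from $v$ on the normal to $J$. The function $K_{V_i\setminus\eta_i}(\cdot,t_i)$ is positive and harmonic in a half-disk of radius $s/2$ and vanishes on its diameter. Therefore
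\[
H_{V_i\setminus\eta_i}(t_i,v)\le Cs^{-1}K_{V_i\setminus\eta_i}(p_i,t_i)\le Cs^{-1}K_\Omega(v,t_i),
\]
where the last step uses monotonicity and Harnack's inequality. So the density in Lemma~\ref{lem:change}~(ii) is at least $c_0s^{2h}$. Integrate over $\eta_1$ and $\eta_2$.
\end{proof}

For the opposite inequality, let $m$ be large and put $\rho:=m^{1/4}$. Assume that $q$ lies between two positive constants, on which $C$ may now depend, and that all domains lie in $B(0,2m)$. Gaussian tails for the Brownian bridge give
\begin{equation}\label{eq:tail}
\fs\{\ell\subset B(0,2m):\ \diam\ell\ge\rho\}\le Cm^2\int_0^\infty T^{-2}e^{-cT-c\rho^2/T}\,dT\le1
\end{equation}
for large $m$.

\begin{definition}\label{def:dock}
A segment $\eta$ in $V'$ with tip $t$ \emph{docks} at $v\in\partial V'$ if the following hold.
\begin{itemize}
\item $B(t,\rho)\subset V'$ and $\eta\not\subset B(t,\rho)$.
\item $V'\setminus\eta$ contains disks $B(w,\rho)$ and $B(w',\rho)$ with $|w-w'|\le3\rho/2$, whose boundaries pass through $t$ and $v$, respectively.
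\item $(V'\setminus\eta)\cap B(v,\rho)$ is a half-disk or a disk slit along a radius.
\end{itemize}
We write $\widehat Q^{x,v}_{V'}$ for $Q_{V'}^{x,v}$ restricted to the curves whose remainder after $\eta$ stays in $B(t,5\rho)$.
\end{definition}

We say that a set $\mathcal A$ of segments from $x$ is \emph{transferable from $V$ to $(V',v)$} if $V$ and $V'$ agree near $x$, and every $\eta\in\mathcal A$ docks at $v$ and satisfies $\dist(\eta,V\setminus V')\ge\rho$.

\begin{lemma}[Cutting]\label{lem:cut}
\begin{enumerate}
\item Let $\mathcal A$ be transferable from $V$ to $(V',v)$, and let $|t-y|\ge2\rho$ on $\mathcal A$. Suppose that $y$ is the tip of a straight slit of length at least $1$, or an analytic point with an exterior tangent disk of radius $1/2$. Then
\[
Q_V^{x,y}(\eta\in\mathcal A)\le e^{C\rho^2}\,\widehat Q_{V'}^{x,v}(\eta\in\mathcal A).
\]
\item Let $\mathcal A_1$ and $\mathcal A_2$ be sets of segments from $x$ and from $y$, transferable from $V$ to $(V_1,v_1)$ and $(V_2,v_2)$. Then
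\begin{multline*}
Q_V^{x,y}\bigl(\eta_1\in\mathcal A_1,\ \eta_2\in\mathcal A_2,\ \eta_1\cap\eta_2=\emptyset,\ |t_1-t_2|\ge2\rho\bigr)\\
\le e^{C\rho^2}\,\widehat Q_{V_1}^{x,v_1}(\eta_1\in\mathcal A_1)\,\widehat Q_{V_2}^{y,v_2}(\eta_2\in\mathcal A_2).
\end{multline*}
\end{enumerate}
\end{lemma}

\begin{proof}
For a docking segment $\eta$, let $k(\eta)$ be the Poisson kernel $K(w,t)$ of the complement of $\eta$ in the Riemann sphere. By Lemma~\ref{lem:ball}~(ii), $K_{V'\setminus\eta}(w,t)\ge c\,k(\eta)$. The third condition in Definition~\ref{def:dock} gives $K_{V'\setminus\eta}(w',v)\ge c/\rho$. So Lemma~\ref{lem:local} yields
\begin{equation}\label{eq:denominator}
Q_{V'\setminus\eta}^{t,v}\bigl(\gamma\subset B(t,5\rho)\bigr)\ge e^{-C\rho^2}k(\eta)^h .
\end{equation}
On the other hand, monotonicity and Lemma~\ref{lem:ball}~(i) give
\begin{equation}\label{eq:numerator}
K_\Omega(z,t)\le Ck(\eta),\qquad|z-t|\ge\rho,
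\end{equation}
for every domain $\Omega$ that is disjoint from $\eta$ and agrees with its complement near $t$.

In (i), choose $z$ on the hyperbolic geodesic of $V\setminus\eta$ from $t$ to $y$ with $|z-t|=\rho$. Then $|z-y|\ge\rho$. Comparison with the complement of a unit segment or of a disk gives $K_{V\setminus\eta}(z,y)\le C$. By the equality case of \eqref{eq:HK} and by \eqref{eq:numerator},
\[
Z_{V\setminus\eta}(t,y)\le Ck(\eta)^h.
\]
In (ii), the same choice on the geodesic from $t_1$ to $t_2$ gives
\[
Z_{V\setminus(\eta_1\cup\eta_2)}(t_1,t_2)\le Ck(\eta_1)^hk(\eta_2)^h.
\]

Each positive loop term in Lemma~\ref{lem:change} is at most $1$, by \eqref{eq:tail}. Finally, the ratio $Q_{V'}^{x,v}(d\eta)/Z_{V'\setminus\eta}(t,v)$ equals $\widehat Q_{V'}^{x,v}(d\eta)$ divided by the left side of \eqref{eq:denominator}. Substituting these bounds into Lemma~\ref{lem:change} proves both parts.
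\end{proof}

\section{Proof of Theorem~\ref{thm:fermat}}
\label{sec:proof2}

By conformal covariance we may assume that $D$ is the unit disk. Extend $q$ radially to $\C$. We dilate by $m$, so that the domain is $D_m:=B(0,m)$ and the mass is $q(z/m)$. We keep the names $x,y$ for the dilated endpoints, and write $d_q$ for the distance between the original ones. Since $H_{D_m}(x,y)$ is a constant times $m^{-2}$, part (i) is equivalent to
\begin{equation}\label{eq:goal}
\log Z_{D_m}(x,y)=-\sigma d_q\,m+o(m).
\end{equation}

\subsection{The constant $\sigma$}

A \emph{block} of length $l$ is an open rectangle $R$ with marked points $v,v'$ on two opposite sides that are at distance $l$ from each other. The marked points must be at distance at least $1$ from the corners. Let $Z_R^{(\lambda)}$ denote $Z_R(v,v')$ for the constant mass $\lambda$. It is invariant under Euclidean isometries, decreases in $\lambda$, and satisfies $Z_R^{(\lambda)}=\lambda^{2h}Z^{(1)}_{\lambda R}$.

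Consider the loops in $B(z,1)$ that disconnect $B(z,1/4)$ from $\partial B(z,1)$ and have duration in $[1,2]$. Call them the \emph{rings} at $z$. Their $\fm$-measure is a positive constant, and each of them meets every curve from $z$ to $\partial B(z,1)$.

A curve crossing a strip of width $l$ passes through at least $l/2-2$ centers of disjoint unit disks in the strip. For mass $1$ it therefore has $\Lambda\ge c(l-4)$. Comparing $R$ with the strip by \eqref{eq:mono}, we find $l_0\ge2$ and $c_1>0$ such that $c_0Z_R^{(1)}\le e^{-c_1l}$ for every block of length $l\ge l_0$. Here $c_0$ is the constant in Lemma~\ref{lem:glue}. We define
\begin{equation}\label{eq:sigma}
\sigma:=\inf\Bigl\{-\frac1l\log\bigl(c_0Z_R^{(1)}\bigr):\ R\text{ a block of length }l\ge l_0\Bigr\}\in[c_1,\infty).
\end{equation}

\subsection{Lower bound}

Fix $\varepsilon>0$ and a block $R$ of length $l\ge l_0$ with $c_0Z_R^{(1)}\ge e^{-(\sigma+\varepsilon)l}$. Choose a simple polygonal path between the original endpoints, lying in $D$ apart from its ends, with edges $e_1,\dots,e_k$. Choose it together with numbers $\lambda_i>\max_{e_i}q$ so that
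\[
\sum_i\lambda_i|e_i|\le d_q+\varepsilon.
\]

Along the dilated edge $me_i$, lay copies of $\lambda_i^{-1}R$, alternating with their mirror images in the direction of the edge. Place them so that the marked points of consecutive copies coincide. Every second marked point then lies on the edge, and the whole chain stays within bounded distance of the edge. Let the chain begin and end on the edge, at distances between $R_0$ and $R_0+2l/\lambda_i$ from its ends. If the constant $R_0$ is large, then for large $m$ the chains are disjoint and lie in $D_m$. Moreover, the mass is at most $\lambda_i$ on a fixed neighborhood of the $i$-th chain.

Fill the $k+1$ gaps by corridors of small fixed width around the path, cut square at the ends of the chains. Intersect the first and last corridors with $D_m$, so that they agree with $D_m$ near $x$ and $y$. The corridors have bounded length. Their partition functions are bounded below independently of $m$, by Lemma~\ref{lem:mean}, \eqref{eq:HK} and Harnack's inequality.

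Now join the pieces one at a time by Lemma~\ref{lem:glue}, taking $s=1/\lambda_i$ inside the $i$-th chain. Each block there contributes a factor of at least $c_0\lambda_i^{-2h}Z^{(\lambda_i)}_{\lambda_i^{-1}R}=c_0Z_R^{(1)}$. The chain has at most $m\lambda_i|e_i|/l$ blocks. The junctions with the corridors contribute a constant. The resulting domain is simply connected, lies in $D_m$, and agrees with it near $x$ and $y$. By \eqref{eq:mono},
\[
Z_{D_m}(x,y)\ge c\,e^{-(\sigma+\varepsilon)(d_q+\varepsilon)m}.
\]
This is the lower bound in \eqref{eq:goal}.

\subsection{Upper bound}

For $p\in\{x,y\}$ put $N_p:=(\bar B(p,1)\setminus D_m)\cup\{sp:s\ge1\}$, and let
\[
V_*:=B(0,2m)\setminus(N_x\cup N_y).
\]
This domain contains $D_m$ and agrees with it near $x$ and $y$. By \eqref{eq:mono}, the next proposition completes the proof of \eqref{eq:goal}.

\begin{proposition}\label{prop:upper}
$Q_{V_*}^{x,y}(\gamma\subset D_m)\le\exp(-\sigma d_q\,m+o(m))$.
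\end{proposition}

\begin{proof}
Fix a small $\delta>0$, and put $r:=\delta m$ and $\rho:=m^{1/4}$. Let $\mathcal N\subset D_m$ be a set of $O(m^2)$ points such that every point of $D_m$ is within distance $1$ of $\mathcal N$.

\medskip\noindent\emph{Step 1: the skeleton.}
Put $u_0:=x$. If $|u_j-y|>2r$, let $B_j:=\bar B(u_j,r)$, and choose $u_{j+1}\in\mathcal N$ within distance $1$ of the last point of $\gamma$ in $B_j$. Stop at the first $n$ with $|u_n-y|\le2r$. The last exit times from the disks $B_j$ are increasing. Hence
\[
|u_{j+1}-u_j|\le r+1,\qquad|u_i-u_j|\ge r-1\quad(i\neq j).
\]
So $n\le C\delta^{-2}$, and there are only $e^{O(\log m)}$ skeletons. We fix one. By the two inequalities, the polygon $u_0u_1\cdots u_n$ is simple.

For a curve starting from $y$, let $\zeta_i$ be its initial segment up to the first visit to $B_i$. Let $E_j$ be the event that, for each $i=j,\dots,n-1$, the segment $\zeta_i$ stays in $D_m$, avoids $B_0\cup\dots\cup B_{i-1}$, and ends within distance $1$ of $u_{i+1}$. This event depends only on $\zeta_j$. The reversal of any $\gamma\subset D_m$ with our skeleton belongs to $E_0$.

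For $0\le j<n$, let $v_j$ be the point of $[u_j,u_{j+1}]$ at distance $r-3\rho$ from $u_j$. Let $V_j$ be $V_*$ slit along the polygon $u_0\cdots u_jv_j$. It is simply connected.

On $E_j$, the segment $\zeta_j$ docks at $v_j$ in $V_j$. To see this, take for $B(w,\rho)$ the disk in $B_j$ tangent to $\partial B_j$ at the tip. Take $w'$ on the continuation of the slit, at distance $\rho$ from $v_j$. Then $|w-w'|=\rho+O(1)$. The earlier edges of the polygon and the sets $N_x,N_y$ are at distance at least $r/2-1$ from the tip, so they do not interfere. Put
\[
F_j:=\widehat Q_{V_j}^{y,v_j}(E_j).
\]
Lemma~\ref{lem:cut}~(i), applied from $V_*$ to $(V_0,v_0)$, gives
\begin{equation}\label{eq:start}
Q_{V_*}^{y,x}(E_0)\le e^{C\rho^2}F_0 .
\end{equation}
Also $F_{n-1}\le H_{V_{n-1}}(y,v_{n-1})^h\le C$. This follows from the equality case of \eqref{eq:HK}, at a point at distance at least $1$ from both ends.

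\medskip\noindent\emph{Step 2: removing one piece.}
Let $j\le n-2$ and write $u:=u_{j+1}$. Take a curve counted in $F_j$ and run it from $v_j$. Let $\eta$ be its initial segment up to the circle $|z-u|=r-2\rho$, and let $t$ be the tip. Then $\eta$ is disjoint from $\zeta_{j+1}$, and their tips are at least $2\rho$ apart.

The part of the curve outside $\zeta_j$ stays within distance $5\rho+1$ of $u$. So $t$ lies on $\zeta_j$, and $|t-u_j|\ge r$. Hence $t$ is within distance $1$ of $u+(r-2\rho)e$ for one of $O(m)$ fixed unit vectors $e$, each making an angle of at least $\pi/4$ with $u_j-u$.

Fix $e$, and use the coordinates $\varphi+i\psi:=(z-u)/e$. Let $\mathcal R$ be the ray from $v_j$ through $u_j$, and put
\[
V':=\{-2r<\varphi<r+\rho,\ |\psi|<2r\}\setminus\mathcal R,\qquad v:=u+(r+\rho)e .
\]
The domains $V'$ and $V_j$ agree near $v_j$. The segment $\eta$ docks at $v$: use the disk of radius $\rho$ tangent to the circle $|z-u|=r-2\rho$ from outside at $t$, and the disk $B(v-\rho e,\rho)$. By the angle condition both are far from $\mathcal R$. The set $V_j\setminus V'$ lies outside $B(u,r-1)$, so it is at distance at least $\rho$ from $\eta$. Similarly, $V_j\setminus V_{j+1}\subset\bar B(u,r-3\rho)$ is at distance at least $\rho$ from $\zeta_{j+1}$. Lemma~\ref{lem:cut}~(ii) therefore gives
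\begin{equation}\label{eq:peel}
F_j\le e^{C\rho^2}F_{j+1}\sum_eZ_{V'}(v_j,v).
\end{equation}

\medskip\noindent\emph{Step 3: comparison with a block.}
Run the curve in $V'$ from $v$ until it hits the line $\varphi=8\rho$. It must do so, because $|v_j-u|\le3\rho+1$. Put
\[
R:=\{5\rho<\varphi<r+\rho,\ |\psi|<2r+5\rho\}.
\]
This rectangle agrees with $V'$ near $v$, and $V'\setminus R\subset\{\varphi\le5\rho\}$. The stopped segment docks at one of $O(m)$ fixed points $v'$ on the side $\varphi=5\rho$, namely one within distance $1$ of the projection of its tip. By Lemma~\ref{lem:cut}~(i),
\[
Z_{V'}(v,v_j)\le e^{C\rho^2}\sum_{v'}Z_R(v,v').
\]
Let $\lambda_{j+1}$ be the minimum of the mass on $\bar B(u,3r)$, which contains $R$. By \eqref{eq:sigma},
\begin{equation}\label{eq:block}
Z_R(v,v')\le Z_R^{(\lambda_{j+1})}\le Ce^{-\sigma\lambda_{j+1}(r-4\rho)} .
\end{equation}

\medskip\noindent\emph{Step 4: conclusion.}
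Combining \eqref{eq:start}--\eqref{eq:block} and summing over skeletons, we get
\[
Q_{V_*}^{x,y}(\gamma\subset D_m)\le e^{C(\delta)\sqrt m}\max\exp\Bigl(-\sigma m\,\delta\sum_{j=1}^{n-1}\lambda_j\Bigr),
\]
where the maximum is over skeletons. The polygon $u_0\cdots u_ny$, scaled by $1/m$, joins the original endpoints in $\overline D$. Let $\omega$ be the modulus of continuity of $q$. The $q$-length of this polygon is at most
\[
\Bigl(1+\frac{\omega(6\delta)}{\min q}\Bigr)\Bigl(1+\frac1r\Bigr)\,\delta\sum_{j=1}^{n-1}\lambda_j+C\delta,
\]
and it is at least $d_q$. Let $m\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection{Concentration on geodesics}

Let $u\in\overline D\setminus\Gamma_q$, and choose $\delta$ with $\bar B(u,2\delta)\cap\Gamma_q=\emptyset$. Let $\chi\colon\C\to[0,1]$ be continuous, equal to $1$ on $B(u,\delta)$, and supported in $\bar B(u,2\delta)$. Put $\tilde q:=(1-\varepsilon\chi)q$. Every path between the endpoints that meets $\bar B(u,2\delta)$ has $q$-length at least $d_q+c$ for some $c>0$. So $d_{\tilde q}=d_q$ if $\varepsilon>0$ is small. Fix such an $\varepsilon$, and mark objects defined from $\tilde q$ by a tilde.

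Suppose that $\gamma\subset D_m$ meets $B(mu,m\delta/2)$. Then $\gamma$ passes through the centers of at least $c\,m$ disjoint unit disks contained in $V_*\cap B(mu,m\delta)$. On the rings at these centers, the density of $\fk-\tilde\fk$ with respect to $\fm$ is bounded below. Also $\fk\ge\tilde\fk$ everywhere. Hence
\[
\Lambda_{V_*}(\gamma)\ge\tilde\Lambda_{V_*}(\gamma)+c'm .
\]
The proof of Proposition~\ref{prop:upper} applies to $\tilde q$, since it uses only that the mass is uniformly continuous and lies between positive constants. Together with \eqref{eq:mono}, this gives
\[
Q_{D_m}^{x,y}\bigl(\gamma\cap B(mu,m\delta/2)\neq\emptyset\bigr)\le e^{-ac'm}\,\tilde Q_{V_*}^{x,y}(\gamma\subset D_m)\le e^{-ac'm-\sigma d_qm+o(m)} .
\]
Divide by $Z_{D_m}(x,y)$ and use \eqref{eq:goal}. The points of $\overline D$ at a given distance or more from $\Gamma_q$ are covered by finitely many disks $B(u,\delta/2)$. This proves (ii).

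If $\Gamma_q$ is a single arc, a curve that joins its ends within a small neighborhood of it is close to it in the Hausdorff metric. The proof of Theorem~\ref{thm:fermat} is complete. \qed

\section{Application}
\label{sec:application}

\subsection{Periodic slits}

Let $(D,x,y)=(\HH,0,\infty)$, and let $U$ be an open rectangle with $\overline U\subset\HH$. Let $A_\varepsilon$ be the union of the horizontal slits of length $l_\varepsilon<\varepsilon/2$ centered at the points of $U\cap\varepsilon\mathbb Z^2$.

\begin{corollary}\label{cor:periodic}
Suppose that $2\pi/(\varepsilon^2\log(1/l_\varepsilon))\to b\in[0,\infty]$ as $\varepsilon\to0$. Then Lawler's SLE$_\kappa$ on the parallel slit half-plane $\HH\setminus A_\varepsilon$ converges in total variation to
\begin{enumerate}
\item SLE$_\kappa$ in $\HH$, if $b=0$;
\item massive SLE$_\kappa$ with potential $b\mathbf 1_U\,dz$, if $0<b<\infty$;
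\item Lawler's SLE$_\kappa$ in $\HH\setminus\overline U$, if $b=\infty$.
\end{enumerate}
\end{corollary}

\begin{proof}
By the classical homogenization theorem~\cite{CM,MK}, $\infty_{A_\varepsilon}$ converges to $b\mathbf 1_U\,dz$ for $b<\infty$ and to $\infty_{\overline U}$ for $b=\infty$. Apply Theorem~\ref{thm:cont}.
\end{proof}

\begin{remark}[Failure at $\kappa=8/3$]\label{rem:sharp}
Take $l_\varepsilon=\varepsilon^k$ with $k>3$, so that $b=\infty$. For $\kappa\le8/3$, the estimate \eqref{eq:onepoint} shows that ordinary SLE$_\kappa$ meets $A_\varepsilon$ with probability $O(\varepsilon^{2k/3-2})\to0$. For $\kappa<8/3$, Corollary~\ref{cor:periodic} says that the slits nevertheless expel the curve from all of $U$. For $\kappa=8/3$, the density \eqref{eq:lawler} is just the indicator of avoiding $A_\varepsilon$, so the limit is ordinary SLE$_{8/3}$ in $\HH$. Thus the continuity of Lawler's measure fails at $\kappa=8/3$.
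\end{remark}

\subsection{Geodesics as limits of SLE}

\begin{corollary}\label{cor:geodesic}
Let $q$ be a function on $\overline\HH$ such that $(1+|z|^2)q(z)$ extends continuously and positively to $\overline\HH\cup\{\infty\}$. Suppose that the metric $q|dz|$ has a unique shortest path $\Gamma$ from $0$ to $\infty$. Then there are parallel slit half-planes on which Lawler's SLE$_\kappa$ converges in probability to $\Gamma$, in the spherical Hausdorff metric.
\end{corollary}

\begin{proof}
Transport $q|dz|$ to the unit disk by a M\"obius map. By Theorem~\ref{thm:fermat}, massive SLE$_\kappa$ with potential $m^2q^2dz$ converges to $\Gamma$ as $m\to\infty$. By Theorem~\ref{thm:closure}~(ii), its law is within $1/m$ in total variation of $\PP^{A_m}$, for some finite union $A_m\subset\HH$ of horizontal slits.
\end{proof}

\section{Concluding remarks}
\label{sec:conclusion}

Our results do not cover $8/3\le\kappa\le4$. At $\kappa=8/3$ the holes act only by being hit. We expect the limits there to involve the natural length of the curve in place of the loop measure. For $\kappa>8/3$ the holes attract the curve, and the inequality \eqref{eq:mono} is lost.

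In Corollary~\ref{cor:geodesic} the number of slits is sent to infinity before the mass. We have not treated a joint limit with prescribed rates. Nor have we computed $\sigma$ or the fluctuations around the geodesic. For $\kappa\ne2$ we make no claim that our massive curves are scaling limits of near-critical lattice models.

Finally, Murayama~\cite[Section~9.2]{Mu} asks how the different extensions of SLE to multiply connected domains are related. Corollary~\ref{cor:periodic} suggests a way to tell them apart. The Komatu--Loewner kernel is built from Brownian motion with darning, which is not absorbed by the slits. We therefore expect that the stochastic Komatu--Loewner evolution of \cite{CF} with drift $-b_{\mathrm{BMD}}$ ignores the slits in case (ii), whereas Lawler's curve acquires a mass. We have not proved this.

\begin{thebibliography}{99}

\bibitem{BBK} M.~Bauer, D.~Bernard and K.~Kyt\"ol\"a, LERW as an example of off-critical SLEs, J. Stat. Phys. 132 (2008), 721--754.

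\bibitem{BF} R.~O.~Bauer and R.~M.~Friedrich, On chordal and bilateral SLE in multiply connected domains, Math. Z. 258 (2008), 241--265.

\bibitem{BDM} J.~Baxter, G.~Dal Maso and U.~Mosco, Stopping times and $\Gamma$-convergence, Trans. Amer. Math. Soc. 303 (1987), 1--38.

\bibitem{Be} V.~Beffara, The dimension of the SLE curves, Ann. Probab. 36 (2008), 1421--1452.

\bibitem{BH} N.~Berestycki and L.~Haunschmid-Sibitz, Near-critical dimers and massive SLE, arXiv:2203.15717.

\bibitem{BS} N.~Berestycki and I.~Sauzedde, Brownian paths as loop-decorated SLEs, arXiv:2602.04673.

\bibitem{Ca} F.~Camia, Off-criticality and the massive Brownian loop soup, arXiv:1309.6068.

\bibitem{CW} D.~Chelkak and Y.~Wan, On the convergence of massive loop-erased random walks to massive SLE(2) curves, Electron. J. Probab. 26 (2021).

\bibitem{CF} Z.-Q.~Chen and M.~Fukushima, Stochastic Komatu--Loewner evolutions and BMD domain constant, Stochastic Process. Appl. 128 (2018), 545--594.

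\bibitem{CM} D.~Cioranescu and F.~Murat, A strange term coming from nowhere, in: Topics in the Mathematical Modelling of Composite Materials, Birkh\"auser, 1997, 45--93.

\bibitem{DMM} G.~Dal Maso and A.~Malusa, Approximation of relaxed Dirichlet problems by boundary value problems in perforated domains, Proc. Roy. Soc. Edinburgh Sect. A 125 (1995), 99--114.

\bibitem{DM} G.~Dal Maso and U.~Mosco, Wiener's criterion and $\Gamma$-convergence, Appl. Math. Optim. 15 (1987), 15--63.

\bibitem{Du} J.~Dub\'edat, SLE and the free field: partition functions and couplings, J. Amer. Math. Soc. 22 (2009), 995--1054.

\bibitem{HW} J.~M.~Hammersley and D.~J.~A.~Welsh, Further results on the rate of convergence to the connective constant of the hypercubical lattice, Quart. J. Math. 13 (1962), 108--110.

\bibitem{Io} D.~Ioffe, Ornstein--Zernike behaviour and analyticity of shapes for self-avoiding walks on $\mathbb Z^d$, Markov Process. Related Fields 4 (1998), 323--350.

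\bibitem{La09} G.~F.~Lawler, Partition functions, loop measure, and versions of SLE, J. Stat. Phys. 134 (2009), 813--837.

\bibitem{La11} G.~F.~Lawler, Defining SLE in multiply connected domains with the Brownian loop measure, arXiv:1108.4364.

\bibitem{LR} G.~F.~Lawler and M.~A.~Rezaei, Minkowski content and natural parameterization for the Schramm--Loewner evolution, Ann. Probab. 43 (2015), 1082--1120.

\bibitem{LSW} G.~F.~Lawler, O.~Schramm and W.~Werner, Conformal restriction: the chordal case, J. Amer. Math. Soc. 16 (2003), 917--955.

\bibitem{LW} G.~F.~Lawler and W.~Werner, The Brownian loop soup, Probab. Theory Related Fields 128 (2004), 565--588.

\bibitem{MS} N.~Makarov and S.~Smirnov, Off-critical lattice models and massive SLEs, arXiv:0909.5377.

\bibitem{MK} V.~A.~Marchenko and E.~Ya.~Khruslov, Homogenization of Partial Differential Equations, Birkh\"auser, 2006.

\bibitem{Mu} T.~Murayama, Loewner chains and evolution families on parallel slit half-planes, J. Math. Anal. Appl. 526 (2023).

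\bibitem{Pa} L.~Papon, Massive SLE$_4$, massive CLE$_4$ and the massive planar GFF, arXiv:2312.11180.

\bibitem{Ra} T.~Ransford, Potential Theory in the Complex Plane, Cambridge University Press, 1995.

\bibitem{RS} S.~Rohde and O.~Schramm, Basic properties of SLE, Ann. of Math. 161 (2005), 883--924.

\bibitem{SW} O.~Schramm and D.~B.~Wilson, SLE coordinate changes, New York J. Math. 11 (2005), 659--669.

\bibitem{Zh} D.~Zhan, Reversibility of chordal SLE, Ann. Probab. 36 (2008), 1472--1494.

\end{thebibliography}

\end{document}
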